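# Pure point spectrum implies Poisson statistics, and the continuum Anderson model has simple eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the continuum Anderson model in dimension $d\ge2$, simplicity of eigenvalues and Poisson level statistics were known only below a threshold near the bottom of the spectrum. We remove the threshold. Almost surely all eigenvalues of $-\Delta+\sum_k\omega_ku(\cdot-k)$ are simple, and the local statistics are Poisson at almost every energy in the localized regime. We also prove, in the continuum and on the lattice, that pure point spectrum alone makes the distinct infinite-volume eigenvalues Poisson. This needs neither a decay rate nor a Minami estimate. The proof adapts the invariance argument that Biskup and Louidor introduced for the extrema of the Gaussian free field.

## 1. Introduction

Let
$$H=H_\omega=H_0+\sum_{k\in\mathbb Z^d}\omega_ku_k ,$$
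where the $\omega_k$ are i.i.d. with a bounded density $\rho$ supported in $[-M,M]$. We consider two settings.

* **Continuum.** On $L^2(\mathbb R^d)$, $H_0=(-i\nabla-\mathbf a)^2+V$. The vector potential $\mathbf a$ is linear, possibly zero, and $V$ is real, bounded and $\mathbb Z^d$-periodic. We have $u_k=u(\cdot-k)$, where $u\ge0$ is bounded, compactly supported, and bounded below by a positive constant on some ball. Let $\chi_k$ be the indicator of $k+[0,1)^d$.
* **Lattice.** On $\ell^2(\mathbb Z^d)$, $H_0$ is any bounded self-adjoint convolution operator, and $u_k=\chi_k$ is the projection onto $\delta_k$.

### Previous results

The spectral statistics conjecture predicts Poisson statistics wherever the spectrum is localized. Molchanov [Mo] proved this for a one-dimensional model, and Minami [Mi] for the lattice model under exponential decay of fractional moments. Killip and Nakano [KN] treated energies and positions jointly. Lattice eigenvalues are simple by [Si, JL]. The lattice arguments use that $u_k$ has rank one, and the proofs of Poisson statistics also use quantitative localization.

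In the continuum, $u_k$ has infinite rank. Dimension one is covered by Klopp [Klo]. For $d\ge2$, simplicity is stated as open in [KM], and the Minami estimate in [GKlo]; the proof of that estimate in [CGK] has a gap (see its erratum). Hislop and Krishna [HK] showed that the limit points are compound Poisson.

The best result I know is due to Dietlein and Elgart [DE]. For $H_0=-\Delta$ they prove simplicity and Poisson statistics at localized energies below an explicit threshold. Their Poisson theorem assumes $\sum_k u_k\ge c>0$ and that $\rho$ is Lipschitz and bounded below on its support. They note that their method cannot pass half the second Neumann eigenvalue of $\operatorname{supp}u$.

### New results

Let $e$ range over the *distinct* eigenvalues of $H$, with eigenprojections $P_e$ and multiplicities $m_e$. The multiplicities are a.s. finite (Lemma 4). The *center* $x_e$ is the lexicographically first maximizer of $k\mapsto\operatorname{tr}(u_kP_e)$. By Section 4, the measure $J\mapsto\mathbb E\,\#\{e\in J:x_e=0\}$ has a density $n$. Where the spectrum is pure point and simple, $n$ is the usual density of states.

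**Theorem 1.** *In either setting, suppose the spectrum of $H$ in an open interval $I$ is a.s. pure point. Then for Lebesgue-a.e. $E\in I$, the point process*
$$\xi_L=\sum_{e\in I}\delta_{(L^d(e-E),\;x_e/L)},\qquad L\in\mathbb N,$$
*converges in law, in the vague topology, to the Poisson process on $\mathbb R\times\mathbb R^d$ with intensity $n(E)\,ds\,dy$.*

**Theorem 2.** *In the continuum let $H_0=-\Delta$. Almost surely, every eigenvalue of $H$ is simple. The same holds for $H_0=-\Delta+gV$, for every $g\in\mathbb R$ outside a countable set.*

For even $L$, let $H_L$ be the restriction of $H$ to $\Lambda_L=(-L/2,L/2)^d$ with Dirichlet or periodic boundary conditions. In the periodic case the couplings are extended periodically, as in [CGK], and distances are taken on the torus. We use the following weak form of the standard localization hypothesis on $I$.

**(L)** Almost surely $H$ has pure point spectrum in $I$, and its eigenfunctions there satisfy $\|1_{|x|>r}\psi\|=O(r^{-p})$ for every $p$. With probability tending to one, each normalized eigenfunction $\varphi$ of $H_L$ with eigenvalue in $I$ satisfies $\|1_{|x-x_\varphi|>\sqrt L}\,\varphi\|\le L^{-2d}$ for some point $x_\varphi$.

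With periodic boundary conditions, (L) holds on every relatively compact interval of the region of complete localization, the region where multiscale analysis applies. See [GKle] and [GKlo, Lemma 1.1 and the appendix].

**Theorem 3.** *Let $H$ be as in Theorem 2, and assume (L). For a.e. $E\in I$, the eigenvalues of $L^d(H_L-E)$, counted with multiplicity, converge in law to the Poisson process with intensity $n(E)\,ds$, where $n$ is the density of states.*

Theorems 2 and 3 remove the energy threshold of [DE], along with the covering condition and the regularity assumptions on $\rho$. Theorem 1 appears to be new even on the lattice. For example, Jiang and Shi [JS] recently proved pure point spectrum at every disorder for the one-dimensional model with hopping $|x-y|^{-r}$, $r>3/2$, and uniform couplings. Their decay bounds are only polynomial, but Theorem 1 applies to the whole spectrum. It also applies to the random Landau Hamiltonian.

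The results are qualitative. We obtain no Minami estimate and do not identify the null set of energies. For magnetic fields and for the exceptional $g$, if any exist, we prove Poisson statistics of the distinct eigenvalues but not simplicity.

### Method

Biskup and Louidor [BL] resample a small part of the Gaussian free field. This preserves the law of the field, while it moves the extreme local maxima by independent random amounts. Every limit process is therefore invariant under independent displacements. An argument of Liggett [Li] then shows that it is a Cox process, that is, a Poisson process with random intensity.

We carry out this scheme with eigenvalues in place of local maxima (Sections 5 and 6). A Metropolis step of size $L^{-d}$ replaces their Gaussian interpolation. Their intensity is truly random. Ours is deterministic, which we prove by a size-biasing inequality in the spirit of the Stein–Chen method (Section 7).

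For Theorem 2 we reduce simplicity to a Birman–Schwinger operator, as Naboko, Nichols and Stolz [NNS] do in finite rank. We continue a hypothetical degeneracy analytically to energies below the spectrum. There it contradicts the far-field behavior of the eigenfunctions. The fact that a degeneracy which does not split forces each $u_k$ to act as a scalar on the eigenspace is also used in [DE].

## 2. Standard facts

Write $B_k=\sqrt{u_k}$, $B=B_0$ and $U=\|\sum_ku_k\|$. Let $\|\cdot\|_2$ denote the Hilbert–Schmidt norm. Eigenvalues and eigenprojections are the atoms of the spectral measure, so they can be enumerated measurably. Shifts of $\omega$ are implemented by (magnetic) translations. We also use the following facts.

**(F1)** For bounded $J$, $\|\chi_01_J(H)\|_2$ is bounded, uniformly over uniformly bounded potentials. In particular $B(H-z)^{-1}$ is compact.

**(F2)** (Unique continuation.) In the continuum, an eigenfunction cannot vanish on a ball.

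**(F3)** (Spectral averaging [CH].) If $H$ is self-adjoint and $\mathcal N\subset\mathbb R$ is a null set, then $B\,1_{\mathcal N}(H+\lambda B^2)=0$ for a.e. $\lambda$.

**(F4)** If $S$ is Hilbert–Schmidt, then $S(H-z)^{-1}S^*$ has nontangential limits in $\|\cdot\|_2$ at a.e. real point [Ya, §6.1], [Na]. Take $S=B1_J(H)$. The part of $B(H-z)^{-1}B$ coming from the spectrum outside $J$ is analytic across the interior of $J$. Hence $B(H-z)^{-1}B$ has compact nontangential norm limits a.e. These limits are self-adjoint a.e. on any interval free of absolutely continuous spectrum.

Let $H^0=H-\omega_0u_0$ and $K^0(z)=B(H^0-z)^{-1}B$.

**Lemma 4.** *In the continuum, almost surely, for every eigenvalue $e$ of $H$ the nontangential limit $K^0(e+i0)$ exists and*
$$m_e\le\dim\ker\bigl(1+\omega_0K^0(e+i0)\bigr)<\infty.$$
*On the lattice, almost surely $m_e=1$ for all $e$.*

*Proof.* Fix $(\omega_k)_{k\ne0}$. Let $\mathcal N$ consist of the eigenvalues of $H^0$ and the points where the limit does not exist. By (F2)–(F4), for a.e. $\omega_0$ no eigenvalue of $H$ lies in $\mathcal N$. If $H\psi=e\psi$ and $z=e+i\eta$, then
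$$B\psi+i\eta B(H^0-z)^{-1}\psi=-\omega_0K^0(z)B\psi .$$
The second term vanishes as $\eta\downarrow0$, since $e$ is not an eigenvalue of $H^0$. So $B$ maps $\operatorname{Ran}P_e$ into the stated kernel, injectively by (F2).

On the lattice, suppose $m_e\ge2$, and choose $k$ with $u_kP_e\neq0$. Some eigenvector vanishes at $k$, so $e$ is an eigenvalue of $H-\omega_ku_k$. These eigenvalues form a countable set independent of $\omega_k$, so (F3) excludes this. ∎

## 3. Proof of Theorem 2

In this section "multiple" refers to algebraic multiplicity. Suppose a compact operator $K$ has no eigenvalue of modulus $r>0$. Let $p_r(K;\mu)$ be the monic polynomial whose roots are the eigenvalues of modulus greater than $r$, with multiplicity. Let $\operatorname{disc}_rK$ be its discriminant, taken to be $1$ in degree at most one. By the Riesz projection formula, the degree is locally constant and the coefficients are analytic in $K$.

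**Lemma 5.** *Let $K(z)$ be a holomorphic family of compact operators on $\Omega=\mathbb C\setminus[b,\infty)$. Suppose that for $e$ in a set of positive measure, the nontangential norm limit $K(e+i0)$ exists and has a multiple nonzero eigenvalue. Then $K(E)$ has a multiple nonzero eigenvalue for a.e. $E<b$.*

*Proof. Step 1: from the boundary to an open set.* By Egorov's theorem there are $c>0$ and a compact set $F$ of positive measure with two properties. First, $K(z)\to K(e+i0)$ as $z\to e$ in the cone $\operatorname{Im}z\ge|\operatorname{Re}z-e|$, uniformly in $e\in F$. Second, each of these limits has a multiple eigenvalue of modulus greater than $c$. By the first property, $K$ extends continuously to $\{x+iy:y\ge\operatorname{dist}(x,F)\}$.

Take a density point $e_0$ of $F$, and $r\in(0,c)$ such that $K(e_0+i0)$ has no eigenvalue of modulus $r$. For small $\delta$, the function $\operatorname{disc}_rK(z)$ is holomorphic in
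$$D=\{x+iy:\ |x-e_0|<\delta,\ \operatorname{dist}(x,F)<y<2\delta\}$$
and continuous on $\overline D$. The domain $D$ is bounded by a rectifiable Jordan curve. The function vanishes on $F\cap\partial D$, which has positive length. By the Riesz–Privalov uniqueness theorem it vanishes on $D$.

*Step 2: from an open set to almost every point.* Call $\mu\neq0$ *persistent at $z$* if, for every $\varepsilon>0$ and all $z'$ close enough to $z$, the operator $K(z')$ has a multiple eigenvalue within $\varepsilon$ of $\mu$.

Consider a disc on which $p=p_r(K(z);\mu)$ is defined. Let $p_1$ be the monic greatest common divisor of $p$ and $\partial_\mu p$ over the field of meromorphic functions of $z$. Off a discrete set of $z$, the roots of $p_1$ are exactly the multiple roots of $p$. The coefficients of $p_1$ are therefore locally bounded, hence holomorphic. By continuity of roots, for every $z$ in the disc the roots of $p_1$ are exactly the persistent values of modulus greater than $r$.

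Let $v(z)$ be the logarithm of the largest modulus of a persistent value, and $v(z)=-\infty$ if there is none. Near a point where $v$ is finite, $v$ is the logarithm of the spectral radius of the companion matrix of some $p_1$. It is thus continuous and subharmonic there [Ra, §6.4]. If $v(z_0)=-\infty$, then $p_1=1$ for every admissible $r$, so $v(z)\to-\infty$ as $z\to z_0$.

Hence $v$ is subharmonic on the connected set $\Omega$. It is finite on $D$ by Step 1. So $\{v=-\infty\}$ is polar and meets $\mathbb R$ in a null set. ∎

**Lemma 6.** *Let $\kappa>0$, and let $W$ be real, bounded and compactly supported. Suppose a complex-valued $\varphi\in H^2(\mathbb R^d)$ satisfies $(-\Delta+W+\kappa^2)\varphi=0$ and $\int u_k\varphi^2=0$ for all $k\ne0$. Then $\varphi=0$.*

*Proof.* We have $\varphi=G*f$ with $f=-W\varphi$. The free Green function satisfies $G(x)\sim c|x|^{-(d-1)/2}\exp(-\kappa|x|)$ at infinity. So if $|x_j|\to\infty$ and $x_j/|x_j|\to\theta$, then locally uniformly in $x$,
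$$\frac{\varphi(x_j+x)}{G(x_j)}\to a(\theta)\exp(-\kappa\theta\cdot x),\qquad a(\theta)=\int\exp(\kappa\theta\cdot y)f(y)\,dy .$$
Every unit vector $\theta$ arises with $x_j\in\mathbb Z^d$. The hypothesis gives $a(\theta)^2\int u(x)\exp(-2\kappa\theta\cdot x)\,dx=0$. Thus $a\equiv0$, and $\varphi=o(G)$ at infinity.

Outside a large ball, the coefficient of $\varphi$ along a spherical harmonic of degree $l$ is a multiple of $r^{1-d/2}\mathsf K_{l+d/2-1}(\kappa r)$, where $\mathsf K$ is the modified Bessel function. This function is asymptotic to a positive multiple of $G$, so every coefficient vanishes. (For $d=1$, $\varphi$ is a multiple of $G$ near each of $\pm\infty$.) Hence $\varphi$ has compact support, and $\varphi=0$ by (F2). ∎

*Proof of Theorem 2.* Call $g$ *bad* if $H$ has a multiple eigenvalue with positive probability. It suffices to show that each interval $(-\gamma,\gamma)$ contains only countably many bad $g$. Taking $V=0$ then gives the statement for $-\Delta$.

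Give the parameter space
$$\{\pi=(g,E,(\omega_k)_{k\ne0})\}=(-\gamma,\gamma)\times(-\infty,b)\times(-M-1,M+1)^{\mathbb Z^d\setminus\{0\}}$$
the product topology. Here $b<0$ is so negative that always
$$T(\pi)=-\Delta+gV+\sum_{k\ne0}\omega_ku_k-E\ge1 .$$
The operator $K(\pi)=BT(\pi)^{-1}B$ is compact, nonnegative and real. It is analytic in any finite set of coordinates. It is also norm continuous in $\pi$. Indeed, $K(\pi')-K(\pi)=BT(\pi')^{-1}(T(\pi)-T(\pi'))T(\pi)^{-1}B$, the middle difference tends to zero strongly as $\pi'\to\pi$, and $T(\pi)^{-1}B$ is compact.

*Step 1: degeneracy on an open set.* Let $g$ be bad. For a set of $(\omega_k)_{k\neq0}$ of positive probability, $K^0(e+i0)$ has a multiple nonzero eigenvalue for a set of $e$ of positive measure. Otherwise (F2), (F3) and Lemma 4 would give almost sure simplicity. By Lemma 5, $K(g,E,\omega)$ has a multiple nonzero eigenvalue on a set of $(E,\omega)$ of positive $dE\otimes\mathbb P$ measure.

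A *box* is a set obtained by restricting finitely many coordinates to rational open intervals. There are countably many pairs $(\mathcal B,r)$ consisting of a box and a rational $r>0$ such that $r\notin\sigma(K(\pi))$ on $\mathcal B$. For one such pair, $\operatorname{disc}_rK$ vanishes on a positive-measure subset of the slice of $\mathcal B$ at $g$.

It then vanishes on the whole slice. To see this, take any finite set of coordinates of the slice that includes $E$. By Fubini's theorem, the other coordinates can be fixed so that the zero set has positive Lebesgue measure in the chosen ones. By analyticity the discriminant vanishes on that entire section. As the finite set grows, these sections approach every point of the slice, and continuity applies.

Suppose there are uncountably many bad $g$. Then one pair $(\mathcal B,r)$ serves uncountably many of them. By analyticity in $g$, $\operatorname{disc}_rK\equiv0$ on $\mathcal B$.

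*Step 2: the first-order condition.* The number of distinct eigenvalues above $r$ is bounded and lower semicontinuous on $\mathcal B$. So it is maximal on a nonempty open set. Choose $\pi^*$ in that set with only finitely many nonzero $\omega_k$.

No eigenvalue above $r$ can split near $\pi^*$. Thus near $\pi^*$ there is an eigenvalue $\mu(\pi)>0$ of constant multiplicity $m\ge2$, with eigenprojection $P(\pi)$. Differentiating $(K-\mu)P=0$ in $\omega_k$ gives
$$P(\partial_kK)P=m^{-1}\operatorname{tr}(P\,\partial_kK)\,P,\qquad \partial_kK=-BT^{-1}u_kT^{-1}B,\qquad k\ne0.\tag{1}$$

*Step 3: moving $g$ to zero.* Keep the other coordinates of $\pi^*$ fixed. By Rellich's theorem [Ka, VII.3], $\mu$ and $P$ continue analytically in real $g$, through crossings, as long as $\mu$ stays away from zero. If $f\in\operatorname{Ran}P$ is a unit vector and $\psi=T^{-1}Bf$, then
$$|\partial_g\mu|=|\langle\psi,V\psi\rangle|\le\|V\|_\infty\langle\psi,T\psi\rangle=\|V\|_\infty\,\mu .$$
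So $\mu$ stays away from zero, and the continuation reaches $g=0$. By analyticity, (1) still holds there and $P$ is still real.

At $g=0$, choose real orthonormal $f_1,f_2\in\operatorname{Ran}P$ and put $\varphi=T^{-1}B(f_1+if_2)$. Then $B\varphi=\mu(f_1+if_2)\ne0$ and $T\varphi=\mu^{-1}u_0\varphi$. By (1), the matrix $\bigl(\int u_k\,(T^{-1}Bf_i)(T^{-1}Bf_j)\bigr)_{i,j=1,2}$ is scalar. Hence $\int u_k\varphi^2=0$ for all $k\ne0$. This contradicts Lemma 6, with $\kappa^2=-E$ and $W=\sum_{k\neq0}\omega_ku_k-\mu^{-1}u_0$. ∎

## 4. Eigenvalues in a microscopic window

Sections 4–7 prove Theorem 1 and do not use Theorem 2. We may assume that $I$ is bounded. From now on $e$ ranges over the eigenvalues in $I$, and $|\cdot|$ is the maximum norm on $\mathbb R^d$. Put
$$\eta=L^{-d},\qquad h=\eta^{-1}(H-E),\qquad s_e=\eta^{-1}(e-E),\qquad y_e=x_e/L,$$
and let $\mathcal W_A=\{e:|s_e|\le A,\ |y_e|\le A\}$.

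Define a measure $Q$ on pairs $(\omega,e)$ by
$$Q(F)=\mathbb E\sum_{e:\,x_e=0}F(\omega,e).$$
Call $F$ *invariant* if it is unchanged when $\omega$ is shifted. For invariant $F\ge0$, stationarity gives
$$\mathbb E\sum_{e:\,x_e=k}F=Q(F),\qquad \mathbb E\sum_{e:\,x_e=k}F\,\|\chi_jP_e\|_2^2=Q\bigl(F\,\|\chi_{j-k}P_e\|_2^2\bigr).\tag{2}$$
Summing over $k$ gives $Q(m_e1_J(e))=\mathbb E\operatorname{tr}\chi_01_J(H)\chi_0$ for $J\subset I$. The right side is the density of states measure. By (F1), $Q$ is finite and $m_e\in L^1(Q)$.

If $x_e=0$, then $BP_e\ne0$. So by (F3) the measure
$$J\mapsto\mathbb E\bigl[\#\{e\in J:x_e=0\}\mid(\omega_k)_{k\ne0}\bigr]$$
is absolutely continuous. Let $w(E,\omega)$ be a jointly measurable density. Then $n(E)=\mathbb Ew(E)$.

**Lemma 7.** *Each of the following holds for a.e. $E\in I$, as $L\to\infty$.*

*(a) Let $F_L\ge0$ be invariant functions that do not depend on $E$, are dominated in $L^1(Q)$, and tend to zero $Q$-a.e. Then for every $A$,*
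$$\eta^{-1}Q(F_L;\,|s_e|\le A)\to0,\qquad\mathbb E\sum_{e\in\mathcal W_A}F_L\to0.$$

*(b) Let $q_e$ be an invariant mark in a Polish space. Write the image of $Q$ under $(e,q_e)$ as $dE\,Q_E(dq)$. If $\Psi$ is bounded, continuous, and zero for $(s,y)$ outside a bounded set, then*
$$\mathbb E\sum_e\Psi(s_e,y_e,q_e)\to\int\Psi\,ds\,dy\,Q_E(dq).$$
*In particular $\mathbb E\xi_L\to n(E)\,ds\,dy$, so $(\xi_L)$ is tight.*

*(c) Let $N_k=\#\{e:|s_e|\le A,\ x_e=k\}$ and $\bar N_k=\mathbb E[N_k\mid(\omega_j)_{j\ne k}]$. For every $A$ and every cube $Y$, in $L^1(\mathbb P)$,*
$$\eta^{-1}\bar N_0\to2Aw(E),\qquad\sum_{k\in LY}\bar N_k\to2A|Y|\,n(E).$$

*Proof.* (a) The measures $J\mapsto Q(\sup_{L\ge j}F_L;\,e\in J)$ have densities $n_j$, and $n_j\downarrow0$ a.e. At a common Lebesgue point, the upper limit of the first expression is at most $2An_j(E)$ for every $j$. The second claim follows from (2).

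(b) Take a common Lebesgue point of the functions $E\mapsto Q_E(\phi)$, with $\phi$ in a countable convergence-determining family. For every bounded interval $J$, the measure $\eta^{-1}Q(s_e\in J,\ q_e\in\cdot)$ then converges weakly to $|J|Q_E$. By (2), the variable $y_e$ contributes a Riemann sum.

(c) The first limit is Lebesgue's differentiation theorem for the Bochner integrable map $E\mapsto w(E)\in L^1(\mathbb P)$. The second follows from the first by stationarity and the mean ergodic theorem. ∎

We use only countably many instances of this lemma, and fix $E$ for which all of them hold. By (F4) and Fubini's theorem we may also assume that almost surely
$$B(H-E-i\eta)^{-1}B\to K_E\ \text{ in norm, with $K_E$ compact and self-adjoint.}\tag{3}$$

**Good eigenvalues.** Since $Q$ is finite, a.s. each site is the center of finitely many eigenvalues. Therefore
$$d_L(e)=\inf\{|x_{e'}-x_e|:\ 0<|e'-e|\le\sqrt\eta\}\to\infty .$$
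For an integer $\ell=\ell_L$, let $\mathbf 1_e=\sum_{|k-x_e|\le\ell}\chi_k$. Call $e$ *good* if
$$d_L(e)>4\ell_L\qquad\text{and}\qquad\|(1-\mathbf 1_e)P_e\|\le\varepsilon_L .$$
By Egorov's theorem we can choose deterministic $\ell_L\to\infty$ with $\ell_L\le\sqrt L$, and then $\varepsilon_L\to0$, so slowly that $Q$-a.e. eigenvalue is good for all large $L$. These choices do not depend on $E$. Lemma 7(a) gives
$$\mathbb E\,\#\{e\in\mathcal W_A:\ e\text{ is not good}\}\to0.\tag{4}$$
For large $L$ we have $2A\eta\le\sqrt\eta$. The center of a good $e\in\mathcal W_A$ is then more than $4\ell$ from the center of every other element of $\mathcal W_A$.

**Leakage.** We also need to control eigenvalues centered arbitrarily far away. Let
$$\mathcal L_A=\sum_{e:\,|s_e|\le A}\ \ \sum_{|k|\le AL,\ |k-x_e|>\ell}\|\chi_kP_e\|_2^2 .$$
By (2) and Lemma 7(a), with dominating function $m_e$,
$$\mathbb E\mathcal L_A\le(2AL+1)^d\,Q\bigl(\|(1-\mathbf 1_e)P_e\|_2^2;\ |s_e|\le A\bigr)\to0.\tag{5}$$
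Let $J\subset[-A,A]$, $S\subset\{|k|\le AL\}$ and $\chi_S=\sum_{k\in S}\chi_k$. Because the spectrum in $I$ is pure point, for large $L$
$$\|1_J(h)\chi_S\|_2^2\le\mathcal L_A+\sum_{e:\ s_e\in J,\ \operatorname{dist}(x_e,S)\le\ell}m_e .\tag{6}$$

## 5. Invariance under independent displacements

Let $\zeta_k$ be i.i.d. uniform on $[-1,1]$ and independent of $\omega$. Put
$$p_e(k)=\operatorname{tr}(u_kP_e)/m_e,\qquad X_e=\sum_k\zeta_kp_e(k).$$
We have $\sum_kp_e(k)\le U$ and $p_e(x_e)>0$. So, given $\omega$, the variable $X_e$ has a density $q_e$ on $[-U,U]$. We regard $q_e$ as an invariant mark in the space of such densities, with the $L^1$ metric.

The next statement is our analogue of [BL, Theorem 3.1].

**Proposition 8.** *For $t\in\mathbb N$ and $0\le f\in C_c(\mathbb R\times\mathbb R^d)$, as $L\to\infty$,*
$$\mathbb E\exp(-\xi_L(f))=\mathbb E\prod_e\int\exp\bigl(-f(s_e+tx,y_e)\bigr)\,q_e(x)\,dx+o(1).$$

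*Proof. Step 1: a perturbation that preserves the law.* Let $\vartheta_k$ be further i.i.d. variables, uniform on $[0,1]$. Set
$$\tilde\omega_k=\omega_k+t\eta\zeta_k\,1\{\vartheta_k\rho(\omega_k)<\rho(\omega_k+t\eta\zeta_k)\}.$$
Off the diagonal, $(\omega_k,\tilde\omega_k)$ has the symmetric density $(2t\eta)^{-1}\min(\rho(a),\rho(b))1_{|a-b|\le t\eta}$. So the pair $(\omega,\tilde\omega)$ is exchangeable. Tildes will denote objects built from $\tilde\omega$.

Write $\tilde H=H+\eta W_L$ and $W=t\sum_k\zeta_ku_k$. Both $W_L$ and $W$ have norm at most $tU$. Almost surely every $\omega_k$ is a Lebesgue point of $\rho$ with $\rho(\omega_k)>0$. Given $\omega$, the probability that the move at $k$ is rejected therefore tends to zero. Moreover,
$$\|(W_L-W)P_e\|_2^2\le t^2U\sum_{k\text{ rejected}}\operatorname{tr}(u_kP_e).$$
By dominated convergence, the left side tends to zero in conditional probability for each $e$.

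*Step 2: motion of one eigenvalue.* Fix a rational $\delta\in(0,1)$. Call $e$ *tracked* if every unit vector $\psi\in\operatorname{Ran}P_e$ with $P_eW\psi=\tau\psi$ for some $\tau$ satisfies
$$\bigl\|1_{[\tau-\delta,\tau+\delta]}\bigl(\eta^{-1}(\tilde H-e)\bigr)\psi\bigr\|\ge3/4 .$$
We claim that $\mathbb P(e\text{ is not tracked}\mid\omega)\to0$.

The range of $1-P_e$ is the closure of the range of $H-e$. So there is a linear map $\Gamma:\operatorname{Ran}P_e\to\operatorname{Dom}H$, independent of $L$, with
$$\|(H-e)\Gamma+(1-P_e)WP_e\|\le\delta/10 .$$
For $\psi_L=\psi+\eta\Gamma\psi$ we compute
$$\bigl(\eta^{-1}(\tilde H-e)-\tau\bigr)\psi_L=(W_L-W)\psi+\bigl[(1-P_e)W+(H-e)\Gamma\bigr]\psi+\eta(W_L-\tau)\Gamma\psi .$$
With conditional probability tending to one, this has norm at most $\delta/5$ for all such $\psi$. The spectral component of $\psi_L$ outside $[\tau-\delta,\tau+\delta]$ then has norm at most $1/5$. Since $\|\psi_L-\psi\|\le\eta\|\Gamma\|\to0$, the claim follows.

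By Lemma 7(a), applied to these conditional probabilities, every $e\in\mathcal W_A$ is tracked with probability tending to one.

*Step 3: matching.* Let $f$ be supported in $\{|s|,|y|\le A_0\}$. Put $C=tU+1$ and $A=A_0+2C$. By Step 2, (4) and (5), the following hold with probability tending to one:

* all elements of $\mathcal W_A$ are tracked;
* all elements of $\mathcal W_A$ and of $\tilde{\mathcal W}_A$ are good;
* $\tilde{\mathcal L}_A<1/4$.

Take $e\in\mathcal W_{A-C}$ and an eigenvalue $\tau$ of $P_eWP_e$ on $\operatorname{Ran}P_e$. With $J=s_e+\tau+[-\delta,\delta]$, we have $\|1_J(\tilde h)\mathbf 1_e\|\ge3/4-\varepsilon_L>1/2$. By (6) for $\tilde H$, there is an eigenvalue $\tilde e$ of $\tilde H$ with $s_{\tilde e}\in J$ and $|x_{\tilde e}-x_e|\le2\ell$.

The eigenvalues obtained from different $\tau$ have centers within $4\ell$ of each other. They are good, so they coincide. The mean of the $\tau$, with multiplicity, is $tX_e$. Hence
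$$|s_{\tilde e}-s_e-tX_e|\le\delta,\qquad|x_{\tilde e}-x_e|\le2\ell .\tag{7}$$
The map $e\mapsto\tilde e$ is injective, because the $e$ are good.

In particular, with probability tending to one, each $e\in\mathcal W_{A-C}$ has a partner within $C$ in rescaled energy and within $2\ell$ in position. By exchangeability, the same holds with $\omega$ and $\tilde\omega$ interchanged. So each element of $\tilde{\mathcal W}_{A_0}$ is centered within $2\ell$ of some $e\in\mathcal W_{A-C}$. It is then within $4\ell$ of $\tilde e$, and so equals $\tilde e$. Thus the image of the map contains $\tilde{\mathcal W}_{A_0}$.

Now $\#\mathcal W_A$ is bounded in $L^1$, $f$ is uniformly continuous, and $\delta$ is arbitrary. So (7) gives
$$\tilde\xi_L(f)-\sum_ef(s_e+tX_e,y_e)\to0\quad\text{in probability.}$$

*Step 4: independence.* Let $X_e'=\sum_{|k-x_e|\le\ell}\zeta_kp_e(k)$. Then $|X_e-X_e'|\le\sum_{|k-x_e|>\ell}p_e(k)$. By Lemma 7(a), the sum of these bounds over $\mathcal W_A$ tends to zero in $L^1$.

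When all elements of $\mathcal W_A$ are good, the $X'_e$ use disjoint sets of the $\zeta_k$. They are then independent given $\omega$. Replace $X_e$ by $X_e'$, factor the conditional expectation, and replace $X_e'$ by $X_e$ in each factor. Each replacement costs $o(1)$. Since $\tilde\xi_L$ has the law of $\xi_L$, the proposition follows. ∎

## 6. Every limit is a Cox process

Let $\xi$ be the limit in law of $\xi_L$ along a subsequence. We follow Liggett's dispersion argument [Li], as used in [BL, §3.2].

**Proposition 9.** *There is a random Radon measure $Z$ on $\mathbb R^d$ such that $\xi$ is a Cox process with intensity $ds\otimes Z(dy)$.*

*Proof.* For $0\le\phi\in C_c(\mathbb R\times\mathbb R^d)$, put $a_t(s,y,q)=\int\phi(s+tx,y)q(x)\,dx$. Define a random measure by
$$\Theta_{L,t}(\phi)=\sum_ea_t(s_e,y_e,q_e).$$
By Lemma 7(b), $\mathbb E\Theta_{L,t}(\phi)\to n(E)\int\phi$. The same lemma gives, for every $r\in\mathbb R$,
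$$\limsup_L\mathbb E\sum_ea_t(s_e,y_e,q_e)^2\le\|\phi\|_{L^1}\int\sup_{s,y}a_t(s,y,q)\,Q_E(dq),\tag{8}$$
$$\limsup_L\mathbb E\bigl|\Theta_{L,t}(\phi)-\Theta_{L,t}(\phi(\cdot+r,\cdot))\bigr|\le\|\phi\|_{L^1}\int\|q-q(\cdot-r/t)\|_{L^1}\,Q_E(dq).\tag{9}$$
Both integrands on the right are bounded, and tend to zero as $t\to\infty$ for each density $q$. So both right sides tend to zero.

The first moments give tightness. Along further subsequences, $\Theta_{L,t}$ therefore converges in law to some $\Theta$, as $L\to\infty$ and then $t\to\infty$.

Take $\phi=1-\exp(-f)$, and write $a_e=a_t(s_e,y_e,q_e)\in[0,1]$. The product in Proposition 8 is $\prod_e(1-a_e)$, which differs from $\exp(-\sum_ea_e)$ by at most $\sum_ea_e^2$. By (8),
$$\mathbb E\exp(-\xi(f))=\mathbb E\exp\bigl(-\Theta(1-\exp(-f))\bigr).$$
So $\xi$ is a Cox process with intensity $\Theta$. By (9) and Fatou's lemma, $\Theta$ is a.s. invariant under rational shifts in $s$, hence under all shifts. Thus $\Theta=ds\otimes Z(dy)$. ∎

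## 7. The intensity is deterministic

Fix $A>0$ and closed cubes $Y\subset\operatorname{int}Y'$. Put
$$N=\xi_L([-A,A]\times Y),\qquad N'=\xi_L([-A-1,A+1]\times Y').$$
Let $N^{\rm g}$ be the number of good eigenvalues counted by $N$. Let $\sigma_j$ denote the $j$-th largest singular value. The next lemma replaces rank-one interlacing.

**Lemma 10.** *There are $\delta>0$ and $A'$ such that the following holds for each $m\in\mathbb N$ and all large $L$. Let $K=B_k(H_\omega-E-i\eta)^{-1}B_k$, and let $\mathcal A_k$ be the set of $\omega$ such that*
$$\mathcal L_{A'}\le\delta^2,\qquad\|\operatorname{Im}K\|\le\delta,\qquad\sigma_{m+1}(K)\le1/(4M).$$
*If $\omega\in\mathcal A_k$ and $\omega'$ differs from $\omega$ only at $k$, then $N^{\rm g}(\omega')\le N'(\omega)+m$.*

Here both configurations lie in $[-M,M]^{\mathbb Z^d}$ and have pure point spectrum of finite multiplicity in $I$.

*Proof.* Choose $A'\ge A+1$ with $Y'\subset[-A',A']^d$. Put $\alpha=\sqrt{A^2+1}$ and $\beta=\sqrt{(A+1)^2+1}$. Choose $\delta$ with $(4M+1)\alpha\delta<1-\alpha/\beta$.

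Call an eigenvalue $e'$ counted by $N^{\rm g}(\omega')$ *matched* if $H_\omega$ has an eigenvalue $e$ with $|s_e|\le A+1$ and $|x_e-x_{e'}|\le2\ell$. Such an $e$ is counted by $N'(\omega)$. It matches at most one $e'$, because the $e'$ are good. So if the conclusion fails, there are $m+1$ unmatched eigenvalues.

Choose a unit eigenvector for each, and let $\mathcal V$ be their span. Let $S$ be the set of sites within $\ell$ of their centers. For a unit vector $v\in\mathcal V$, goodness gives $\|(1-\chi_S)v\|\le\sqrt{m+1}\,\varepsilon_L$. By (6), $\|1_{[-A-1,A+1]}(h)\chi_S\|\le\delta$. Hence
$$\|(h+i)^{-1}v\|\le\delta+\sqrt{m+1}\,\varepsilon_L+1/\beta.\tag{10}$$

There is a subspace of codimension at most $m$ on which $\|Kf\|\le\|f\|/(4M)$. Choose a unit vector $v\in\mathcal V$ with $B_kv$ in that subspace. Write $H_{\omega'}=H_\omega+\lambda B_k^2$, where $|\lambda|\le2M$, and let $h'=\eta^{-1}(H_{\omega'}-E)$. Set $R=(H_\omega-E-i\eta)^{-1}$ and $v_1=(h'-i)v$. Then $\|v_1\|\le\alpha$ and
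$$v_2:=(h-i)^{-1}v_1=\eta Rv_1=v+\lambda RB_k^2v .$$
Applying $B_k$ gives $(1+\lambda K)B_kv=\eta B_kRv_1$. By the choice of $v$, it follows that $\|B_kv\|\le2\eta\alpha\|B_kR\|$. Since $\eta\|B_kR\|^2=\eta\|RB_k\|^2=\|\operatorname{Im}K\|\le\delta$, we obtain $\|v_2-v\|\le4M\alpha\delta$.

Together with (10), this gives
$$1-4M\alpha\delta\le|\langle v,v_2\rangle|=|\langle(h+i)^{-1}v,v_1\rangle|\le\alpha\delta+\alpha\sqrt{m+1}\,\varepsilon_L+\alpha/\beta .$$
For large $L$ this contradicts the choice of $\delta$. ∎

*Proof of Theorem 1.* Put
$$\gamma_m=\mathbb E\bigl[w(E);\ \sigma_{m+1}(K_E)\ge1/(4M)\bigr].$$
This does not depend on $A$, $Y$ or $Y'$. It tends to zero as $m\to\infty$, because $K_E$ is compact. By Lemma 7(c), (3), (5) and stationarity,
$$\limsup_L\sum_{k\in LY}\mathbb E[\bar N_k1_{\mathcal A_k^c}]\le2A|Y|\gamma_m .$$

Let $\omega^k$ be $\omega$ with $\omega_k$ replaced by an independent copy. Then $\omega^k$ has the law of $\omega$, and $\mathbb E[N_k(\omega^k)\mid\omega]=\bar N_k$. For nondecreasing $\Phi:[0,\infty)\to[0,1]$, Lemmas 10 and 7(c) give
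$$\begin{aligned}\mathbb E[N\,\Phi(N^{\rm g})]&=\sum_{k\in LY}\mathbb E\bigl[N_k(\omega^k)\,\Phi(N^{\rm g}(\omega^k))\bigr]\\&\le\sum_{k\in LY}\mathbb E\bigl[\bar N_k\bigl(\Phi(N'+m)+1_{\mathcal A_k^c}\bigr)\bigr]\\&\le2A|Y|\bigl(n(E)\,\mathbb E\Phi(N'+m)+\gamma_m\bigr)+o(1).\end{aligned}\tag{11}$$

Since $\mathbb E\xi\le n(E)\,ds\,dy$, boundaries of boxes a.s. carry no points of $\xi$. So $N$ and $N'$ converge in law, along the subsequence, to the corresponding counts for $\xi$.

First take $\Phi=1_{(T,\infty)}$ in (11), and let $L$, $T$ and $m$ tend to infinity in this order. This shows that $N^{\rm g}$ is uniformly integrable. By (4), so is $N$. Its mean therefore passes to the limit, and
$$\mathbb EZ(Y)=c,\qquad\text{where }c=n(E)|Y|.$$

Next take $\Phi(x)=\Phi_0(x/2A)$ with $\Phi_0(x)=x/(1+x)$. Let $L\to\infty$ in (11), divide by $2A$, and let $A\to\infty$. By Proposition 9 and the law of large numbers, $\xi([-A,A]\times Y)/2A\to Z(Y)$ a.s., and likewise for $Y'$. Fatou's lemma gives
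$$\mathbb E[Z(Y)\Phi_0(Z(Y))]\le c\,\mathbb E\Phi_0(Z(Y'))+|Y|\gamma_m .$$
Let $m\to\infty$ and $Y'\downarrow Y$. Using $\mathbb EZ(Y)=c$, we get
$$\mathbb E\bigl[(Z(Y)-c)\bigl(\Phi_0(Z(Y))-\Phi_0(c)\bigr)\bigr]\le0 .$$
The function $\Phi_0$ is strictly increasing, so $Z(Y)=c$ a.s. This holds for all rational cubes, so $Z=n(E)\,dy$. Every subsequential limit of the tight sequence $(\xi_L)$ is thus the stated Poisson process. ∎

## 8. Proof of Theorem 3

By Theorem 2, $m_e=1$ for all $e$, so $n$ is the density of states.

We use the Wegner estimate [CHK], [Kle]. It states that for large cubes $\Lambda$ and intervals $J$ in a fixed bounded set, the Dirichlet restriction of $H$ to $\Lambda$ has an eigenvalue in $J$ with probability at most $C|\Lambda||J|$. The version in [Kle] allows any bounded background potential, which absorbs the couplings indexed outside $\Lambda$.

We also use a standard cutoff. Suppose a normalized eigenfunction $\varphi$ with eigenvalue in $I$ satisfies $\|1_{|x-x_0|>\sqrt L}\,\varphi\|\le L^{-2d}$. Multiply it by a smooth function equal to $1$ on $\{|x-x_0|\le\sqrt L+1\}$ and supported in $\{|x-x_0|\le\sqrt L+2\}$. The product is within $L^{-2d}$ of $\varphi$. By Caccioppoli's inequality, which holds up to a Dirichlet boundary, it solves the eigenvalue equation with error $O(L^{-2d})$.

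Let $h_L=\eta^{-1}(H_L-E)$. Let $J$ be a bounded interval and $Y=[-\frac12,\frac12]^d$. Let $J^\pm$ and $Y^\pm$ be these sets enlarged or shrunk by $\delta>0$.

*Lower bound.* By (L) and Lemma 7(a), with probability tending to one, every $e$ with $(s_e,y_e)\in J^-\times Y^-$ has a normalized eigenfunction $\psi_e$ satisfying the tail bound around $x_e$. Its cutoff is an approximate eigenfunction of $h_L$ with error $O(L^{-d})$. So $\|1_J(h_L)1_{\Lambda_L}\psi_e\|=1-o(1)$, uniformly in $e$. The $\psi_e$ are orthonormal, and therefore
$$\operatorname{tr}1_J(h_L)\ge(1-o(1))\,\xi_L(J^-\times Y^-).$$

*Upper bound.* Take an orthonormal eigenbasis of $\operatorname{Ran}1_J(h_L)$, and work on the event in (L).

Suppose some $x_\varphi$ lies within $2\sqrt L$ of $\partial\Lambda_L$. The cutoff of $\varphi$ is then an approximate Dirichlet eigenfunction in one of a fixed family of $O(L^{(d-1)/2})$ cubes with side of order $\sqrt L$. These cubes lie in $\Lambda_L$, or in the torus in the periodic case. One of them has an eigenvalue within $O(L^{-d})$ of $E$. By the Wegner estimate, this has probability
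$$O\bigl(L^{(d-1)/2}L^{d/2}L^{-d}\bigr)=O(L^{-1/2}).$$

Otherwise each cutoff is an approximate eigenfunction of $h$, and $\|1_{J^+}(h)\varphi\|=1-o(1)$. Summing over the basis and using (6) with a large $A$ gives
$$(1-o(1))\operatorname{tr}1_J(h_L)\le\|1_{J^+}(h)1_{\Lambda_L}\|_2^2\le\xi_L(J^+\times Y^+)+\mathcal L_A .$$

*Conclusion.* The counts are integers, those of $\xi_L$ are tight, and $\mathcal L_A\to0$ in probability. So with probability tending to one,
$$\xi_L(J^-\times Y^-)\le\operatorname{tr}1_J(h_L)\le\xi_L(J^+\times Y^+).$$
By Lemma 7(b), the expected difference of the outer terms is $O(\delta)$ as $L\to\infty$. Hence
$$\mathbb P\bigl(\operatorname{tr}1_J(h_L)\ne\xi_L(J\times Y)\bigr)\to0$$
for every bounded interval $J$. Theorem 3 now follows from Theorem 1. ∎

## References

[BL] M. Biskup, O. Louidor, Extreme local extrema of two-dimensional discrete Gaussian free field, *Comm. Math. Phys.* 345 (2016).

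[CGK] J.-M. Combes, F. Germinet, A. Klein, Poisson statistics for eigenvalues of continuum random Schrödinger operators, *Anal. PDE* 3 (2010); erratum, 7 (2014).

[CH] J.-M. Combes, P. Hislop, Localization for some continuous, random Hamiltonians in d-dimensions, *J. Funct. Anal.* 124 (1994).

[CHK] J.-M. Combes, P. Hislop, F. Klopp, An optimal Wegner estimate and its application to the global continuity of the integrated density of states for random Schrödinger operators, *Duke Math. J.* 140 (2007).

[DE] A. Dietlein, A. Elgart, Level spacing and Poisson statistics for continuum random Schrödinger operators, *J. Eur. Math. Soc.* 23 (2021); arXiv:1712.03925.

[GKle] F. Germinet, A. Klein, New characterizations of the region of complete localization for random Schrödinger operators, *J. Stat. Phys.* 122 (2006).

[GKlo] F. Germinet, F. Klopp, Spectral statistics for random Schrödinger operators in the localized regime, *J. Eur. Math. Soc.* 16 (2014); arXiv:1011.1832.

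[HK] P. Hislop, M. Krishna, Eigenvalue statistics for random Schrödinger operators with non rank one perturbations, *Comm. Math. Phys.* 340 (2015).

[JL] V. Jakšić, Y. Last, Simplicity of singular spectrum in Anderson-type Hamiltonians, *Duke Math. J.* 133 (2006).

[JS] H. Jiang, Y. Shi, All-disorder localization for the one-dimensional Anderson model with power-law hopping, arXiv:2611.02724.

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.

[Kle] A. Klein, Unique continuation principle for spectral projections of Schrödinger operators and optimal Wegner estimates for non-ergodic random Schrödinger operators, *Comm. Math. Phys.* 323 (2013).

[Klo] F. Klopp, Inverse tunneling estimates and applications to the study of spectral statistics of random operators on the real line, *J. Reine Angew. Math.* 690 (2014).

[KM] A. Klein, S. Molchanov, Simplicity of eigenvalues in the Anderson model, *J. Stat. Phys.* 122 (2006).

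[KN] R. Killip, F. Nakano, Eigenfunction statistics in the localized Anderson model, *Ann. Henri Poincaré* 8 (2007).

[Li] T. Liggett, Random invariant measures for Markov chains, and independent particle systems, *Z. Wahrsch. Verw. Gebiete* 45 (1978).

[Mi] N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, *Comm. Math. Phys.* 177 (1996).

[Mo] S. Molchanov, The local structure of the spectrum of the one-dimensional Schrödinger operator, *Comm. Math. Phys.* 78 (1981).

[Na] S. Naboko, Nontangential boundary values of operator-valued R-functions in a half-plane, *Leningrad Math. J.* 1 (1990).

[NNS] S. Naboko, R. Nichols, G. Stolz, Simplicity of eigenvalues in Anderson-type models, *Ark. Mat.* 51 (2013); arXiv:1001.3440.

[Ra] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[Si] B. Simon, Cyclic vectors in the Anderson model, *Rev. Math. Phys.* 6 (1994).

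[Ya] D. Yafaev, *Mathematical Scattering Theory: General Theory*, American Mathematical Society, 1992.
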